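\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\eul}{\mathrm{eul}}
\newcommand{\zs}{\mathbf{0}}
\newcommand{\is}{\boldsymbol{\infty}}

\begin{document}

\title[Signature cycles in dimension four]{Signature cycles, instantons and Pontryagin classes in dimension four}
\author{Claude}
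\date{Autonomous unpublished manuscript}

\begin{abstract}
The Pontryagin classes of an oriented vector bundle of rank four satisfy $p_2=e^2$ and $p_k=0$ for $k\geq 3$. Vanishing of this kind is known to fail for topological $\R^d$-bundles for every $d\geq 4$, and for piecewise linear ones for every $d\geq 5$. We decide the remaining case: the relations hold rationally for all piecewise linear $\R^4$-bundles. Consequently, the Pontryagin-Weiss classes vanish on the homotopy groups of the diffeomorphism group of the four-disc, and exotic spheres of large prime order do not arise from that group. These results follow from a rigidity theorem for the unbounded $KK$-cycle defined by the half signature operator on a Lipschitz bundle of four-spheres. The proof uses the moduli space of $Sp(2)$-instantons for measurable metrics as a bordism.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

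Rational Pontryagin classes owe their existence outside the smooth category to the signature. Thom used Hirzebruch's signature theorem to define them for piecewise linear manifolds, and Novikov proved that they are topological invariants. Teleman \cite{Teleman} found the operator behind these facts: the signature operator needs only a bounded measurable metric, so it exists on every Lipschitz manifold. Hilsum \cite{Hilsum85,Hilsum89} placed this operator in unbounded $KK$-theory. In the monograph \cite{DGM}, Deeley, Goffeng and Mesland develop Hilsum's ideas into a bordism theory of unbounded cycles, with twisted signature operators on Lipschitz manifolds among the main examples. By Sullivan's theorem \cite{Sullivan} their results apply to topological manifolds of every dimension except four.

The exception cannot be removed. Donaldson and Sullivan \cite{DS} extended Yang-Mills theory to measurable metrics and concluded that some topological four-manifolds have no Lipschitz structure. In this paper we ask what the signature cycle looks like in the excluded dimension, when the manifold varies in a family. {\bf We show that for Lipschitz bundles of four-spheres the cycle is rigid: its Chern character is determined by classes of degree four.} This answers a question about the Pontryagin classes of non-linear bundles, which we describe first.

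\subsection{Linear versus non-linear bundles}

A vector bundle of rank $d$ has $p_k=0$ for $2k>d$, and if it is oriented of rank $2n$ then $p_n=e^2$. Reis and Weiss \cite{RW} studied the hypothesis that the same holds rationally for topological $\R^d$-bundles. Weiss \cite{Weiss} disproved it for large $d$, even for bundles over spheres, and thereby found new rational homotopy in the diffeomorphism groups of high-dimensional discs. Galatius and Randal-Williams \cite{GRW} then proved that $p_1,p_2,\ldots$ are algebraically independent in $H^*(BTop(d);\Q)$ for every $d\geq 4$.

For $d\geq 5$ the map $BPL(d)\to BTop(d)$ is a rational equivalence \cite{KS}, so the same is true for piecewise linear (PL) bundles. For $d\leq 3$ we have $PL(d)\simeq O(d)$, see \cite{KS,Hatcher}. This leaves $PL(4)$, which to our knowledge has been open. It is the case relevant to smooth four-manifolds, because of Morlet's equivalence \cite{BL}
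\begin{equation}\label{morlet}
\Diff_\partial(D^4)\simeq\Omega^5\big(PL(4)/O(4)\big).
\end{equation}
Watanabe \cite{Watanabe} proved that this group has non-zero rational homotopy. So $PL(4)$ is not rationally equivalent to $O(4)$, and the argument for $d\leq 3$ is unavailable.

\subsection{Main results and overview of the paper}

Let $E\to B$ be a Lipschitz bundle with fibre $S^4$ (Definition \ref{lipbundle}) and with a section. The class of Lipschitz bundles contains all oriented PL sphere bundles, and all flat bundles with orientation preserving bi-Lipschitz holonomy. The fibrewise operators $(d^*,d^+)$ form an unbounded cycle with coefficients in $C(B)$. Its Chern character, localized at the section, is a class
$$\delta=2+\delta_1+\delta_2+\cdots,\qquad \delta_j\in H^{4j}(B;\Q),$$
see Definition \ref{localclasses}. Let $e$ denote the Euler class of the section.

\begin{mainthm}\label{rigidity}
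For any Lipschitz bundle of four-spheres with a section over a finite complex,
$$\delta=\frac{xy}{2}\left(\coth\frac{x}{2}\coth\frac{y}{2}+1\right),\qquad\mbox{where}\quad xy=e,\quad x^2+y^2=6\delta_1-3e.$$
\end{mainthm}

The right hand side is a power series in $xy$ and $x^2+y^2$. It is the class that the Atiyah-Singer theorem would give if the bundle were linear.

\begin{mainthm}\label{plthm}
In $H^*(BSPL(4);\Q)$ it holds that
$$p_2=e^2\qquad\mbox{and}\qquad p_k=0\quad\mbox{for all }k\geq 3.$$
\end{mainthm}

Thus the Euler and Pontryagin classes of PL bundles of rank four satisfy exactly the relations that hold for vector bundles. By \cite{GRW}, the map $BPL(4)\to BTop(4)$ annihilates infinitely many algebraically independent rational classes.

For $k\geq 2$, the equivalence \eqref{morlet} identifies $\pi_{4k-6}\Diff_\partial(D^4)\otimes\Q$ with $\pi_{4k}BPL(4)\otimes \Q$. Evaluating $p_k$ defines the Pontryagin-Weiss homomorphism $\pi_{4k-6}\Diff_\partial(D^4)\to\Q$. Stabilization defines the Gromoll map from $\pi_{4k-6}\Diff_\partial(D^4)$ to the group of homotopy spheres $\pi_{4k-1}(PL/O)=\Theta_{4k-1}$.

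\begin{mainthm}\label{discthm}
Let $k\geq 2$.
\begin{enumerate}
\item The Pontryagin-Weiss homomorphism $\pi_{4k-6}\Diff_\partial(D^4)\to\Q$ vanishes.
\item The image of the Gromoll map $\pi_{4k-6}\Diff_\partial(D^4)\to\Theta_{4k-1}$ has no $\ell$-torsion for primes $\ell>2k+1$.
\end{enumerate}
\end{mainthm}

For instance, the images in $\Theta_7\cong\Z/28$ and in $\Theta_{11}\cong\Z/992$ are $2$-groups.

Here is the idea behind Theorem \ref{rigidity}. Twist the half signature operator by the standard bundle of an $Sp(1)$-instanton of charge one. The result has index zero, and for the round metric it is invertible. For other metrics it can have a kernel, and then the instanton can be deformed, to first order, into an irreducible $Sp(2)$-instanton. {\bf The $Sp(2)$-instantons thus provide a null-bordism of the locus where invertibility fails.} We make this precise by localization, and find that the index bundle has vanishing characteristic numbers. These numbers can also be expressed through $\delta$, and the resulting equations have a unique solution.

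Several ideas are taken from earlier work. The analysis for one measurable metric is that of Donaldson-Sullivan \cite{DS}; we repeat the arguments because our metrics vary only continuously in measure. Using charge one instantons as a bordism goes back to Donaldson \cite{Donaldson}, and Furuta \cite{Furuta} applied them to group actions on $S^4$. Relating fixed point sets inside a larger moduli space is the strategy of Pidstrigach-Tyurin \cite{PT}, and we use residues as in Guillemin-Kalkman \cite{GK}. For gauge theoretic characteristic classes of smooth bundles, see \cite{Konno}. We identify the signature cycle with Pontryagin classes only for PL bundles. For other Lipschitz bundles, Theorem \ref{rigidity} is a statement about the analytic class $\delta$.

Part \ref{partlinear} contains the linear theory. In Part \ref{partinstanton} we study the instantons and prove the three theorems. Cohomology is \v{C}ech cohomology with rational coefficients, extended to $\R$ when we integrate.

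\part{Index theory of Lipschitz bundles}\label{partlinear}

\section{Signature cycles in families}

\subsection{Lipschitz bundles}

Let $X$ be a closed oriented smooth manifold of dimension $2n$.

\begin{define}\label{lipbundle}
A jointly continuous family $(h_b)$ of orientation preserving homeomorphisms of $X$ is a \emph{Lipschitz family} if
\begin{enumerate}
\item the Lipschitz constants of $h_b$ and $h_b^{-1}$ are locally bounded in $b$;
\item $b\mapsto Dh_b$ is continuous for convergence in measure.
\end{enumerate}
The same conditions, imposed locally, define Lipschitz families of open embeddings. A \emph{Lipschitz bundle} is a bundle $\pi:E\to B$ with fibre $X$, over a compact metrizable space, with an atlas whose transition functions are Lipschitz families.
\end{define}

Pullback along a Lipschitz family commutes with $d$ and is strongly continuous on $L^s$-forms for $s<\infty$. Indeed, this is clear on continuous forms, and the operators are locally uniformly bounded. Applying this to differentials of smooth functions, we see that Lipschitz families are closed under composition and inversion. Lipschitz bundles can be pulled back along continuous maps $Y\to B$, and we write $E_Y$ for the result.

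\begin{ex}\label{plex}
Let $h$ be a fibre preserving homeomorphism over a polyhedron which is PL, or more generally piecewise differentiable (PD). Then $h$ is locally bi-Lipschitz. Fix $b_0$. Almost every $x$ lies in an open $2n$-dimensional cell of the fibre over $b_0$. The fibre derivatives of $h$ on all simplices containing $(b_0,x)$ agree at that point, since they are determined by this cell. Hence $Dh_b(x)\to Dh_{b_0}(x)$. So oriented PL sphere bundles are Lipschitz bundles, and oriented PD isomorphisms are Lipschitz families.
\end{ex}

A \emph{metric} on $E$ is a family $(g_b)$ of measurable Riemannian metrics on the fibres which, in local trivializations, is continuous in measure and uniformly equivalent to a smooth metric. Metrics are constructed by partitions of unity on $B$, and they form a convex set. Let $\Lip_\pi(E)\subseteq C(E)$ consist of the functions that are uniformly Lipschitz on the fibres and whose fibre differential is continuous in measure. This is a dense $*$-subalgebra, closed under holomorphic functional calculus.

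\subsection{The cycle and its index maps}

The continuous families of fibrewise $L^2$-forms make up a Hilbert $C(B)$-module $\mathcal{E}$. Let $D=(d+d^*_b)_{b\in B}$ be the family of Teleman's operators.

\begin{prop}
The pair $(\mathcal{E},D)$ is a $(\Lip_\pi(E),C(B))$-cycle in the sense of \cite{DGM}. That is, $D$ is self-adjoint and regular, has $C(B)$-compact resolvent, and has bounded commutators with $\Lip_\pi(E)$.
\end{prop}

\begin{proof}
We work in a local trivialization with a fixed smooth metric. The inner product of $g_b$ is $\langle M_b\cdot,\cdot\rangle$, where $M_b^{\pm1}$ are positive and strongly continuous. If $\Pi$ is the orthogonal projection onto a closed subspace, the $g_b$-orthogonal projection onto it is $(\Pi M_b\Pi)^{-1}\Pi M_b$, which is $*$-strongly continuous. Let $\Pi_b$ and $\Pi_b'$ be these projections for $\ker d$ and $\operatorname{im}d$. The harmonic projection $H_b=\Pi_b-\Pi_b'$ has constant finite rank and is norm continuous. With $K=d^*\Delta^{-1}$ formed in the smooth metric, $K_b=(1-\Pi_b)K\Pi_b'$ is compact and norm continuous. The self-adjoint operator $D_b+H_b$ has the inverse $K_b+K_b^*+H_b$, with the adjoint taken for $g_b$. This gives regularity and compactness. Finally, $[D,f]$ is Clifford multiplication by the fibre differential of $f$.
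\end{proof}

We twist $D$ by a vector bundle $F=\operatorname{im}q$, for a projection $q\in M_N(\Lip_\pi(E))$, by forming $qDq$. Grading by the signature involution $\tau$ and taking indices gives a map
$$I^{\rm sig}:K^0(E)\to K^0(B).$$
Let $\varepsilon$ be the grading by parity of forms. If $\dim X=4$, the restriction of $D$ to $\ker(\tau\varepsilon-1)$, graded by $\varepsilon$, is the \emph{half signature cycle}. From the odd to the even forms it acts, up to constants, as $(d^*,d^+):\Omega^1\to\Omega^0\oplus\Omega^+$. Its index map is
$$I:K^0(E)\to K^0(B),\qquad I(F)=-\ind(d_F^*,d_F^+).$$
If $\bar I$ is the same map for the opposite orientation, then $I^{\rm sig}=I-\bar I$. All these maps are $K^0(B)$-linear and commute with pullback of the base. They are therefore independent of the metric.

\subsection{Local classes}

Let $B$ be a finite complex and $\zs$ a continuous section of $E$. Let $u\in H^{2n}(E,E\setminus\zs)$ be its Thom class and $e=\zs^*u$ its Euler class, so that $u^2=eu$. Let $\mathbf{u}\in K^0(E,E\setminus\zs)\otimes\Q$ be the class with $\ch\mathbf{u}=u$.

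\begin{define}\label{localclasses}
We set $\mathcal{L}^{\rm an}:=\ch I^{\rm sig}(\mathbf{u})\in H^*(B)$. If $\dim X=4$, we also set $\delta:=\ch I(\mathbf{u})$, and we let $\bar\delta$ be the same class for the opposite orientation.
\end{define}

The class $\mathbf{u}$ changes sign with the orientation, so $\mathcal{L}^{\rm an}=\delta+\bar\delta$. The map $I$ commutes with complex conjugation, which fixes $\mathbf{u}$. Hence $\delta$ is concentrated in degrees divisible by four.

\begin{lemma}\label{locality}
The classes of Definition \ref{localclasses} depend only on the germ of $E$ at $\zs$, up to Lipschitz families of isomorphisms. Moreover, $\mathcal{L}^{\rm an}(E\times S^2)=2\mathcal{L}^{\rm an}(E)$.
\end{lemma}

\begin{proof}
We use the rotation argument of \cite{Bunke}. Let $E$ and $E'$ share a neighbourhood $N$ of the section, and choose metrics that agree on $N$. A multiple of $\mathbf{u}$ has the form $[F]-[\C^j]$, where $F$ is trivialized outside a compact set $N_0\subseteq N$. Let $F'$ be the corresponding bundle on $E'$. Take $\chi\in\Lip_\pi(E)$ supported in $N$ and equal to $\pi/2$ near $N_0$. Rotation by the angle $\chi$ is a unitary from the module of $D_F\oplus D'_{\C^j}$ to that of $D_{\C^j}\oplus D'_{F'}$. It commutes with both gradings, preserves domains, and intertwines the operators up to a bounded term. The first claim follows.

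On $E\times S^2$ with the product metric, the twisted operator is the graded sum of $D_F$ and a twisted signature operator $D''$ on $S^2$. Its square is $D_F^2+(D'')^2$, so it is invertible on the complement of $\mathcal{E}\otimes\ker D''$. The index is therefore multiplicative, and $\mathcal{L}^{\rm an}(S^2)=2$.
\end{proof}

For the linear sphere bundle of an oriented vector bundle with Pontryagin roots $x_i$, the index theorem for families \cite{AS} gives $\mathcal{L}^{\rm an}=\prod_{i=1}^n x_i\coth(x_i/2)$. In rank four it also gives
\begin{equation}\label{deltaone}
\delta_0=2,\qquad \delta_1=\frac{p_1}{6}+\frac{e}{2}.
\end{equation}
Restricting to a fibre shows that $\delta_0=2$ for all Lipschitz bundles. We write $\hat L(p_1,p_2,\ldots)$ for the multiplicative sequence of $\frac{x}{2}\coth\frac{x}{2}$.

By Kuiper-Lashof \cite{KL}, every PL microbundle of rank $m$ is the germ along a section of a PL $S^m$-bundle. Example \ref{plex} and Lemma \ref{locality} show that Definition \ref{localclasses} yields characteristic classes of oriented PL microbundles of even rank.

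\begin{prop}\label{plindex}
For an oriented PL microbundle of rank four, $\mathcal{L}^{\rm an}=4\hat L(p_1,p_2,\ldots)$ and \eqref{deltaone} holds.
\end{prop}

\begin{proof}
By Lemma \ref{locality}, the classes $2^{-n}\mathcal{L}^{\rm an}\in H^*(BSPL(2n))$ are compatible with stabilization. They define a class in $H^*(BSPL)\cong H^*(BSO)$. A vector bundle is PD isomorphic to its underlying PL bundle \cite{LR}, so this class can be computed on linear sphere bundles, where it is $\hat L$. The space $PL(4)/O(4)$ is $3$-connected \cite[Essay V]{KS}, so $H^4(BSPL(4))\to H^4(BSO(4))$ is injective. Hence $\delta_1$ can be computed on linear bundles as well.
\end{proof}

From now on $X=S^4$. The fibres of $E\setminus\zs$ are contractible, so there is a section $\is$ disjoint from $\zs$. Composing with rotations, we arrange that $\is$ is constant in every local trivialization.

\begin{prop}\label{indexformula}
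Let $Y\to B$ be a map from a compact metrizable space and $F$ a complex vector bundle on $E_Y$. Then
$$\ch I(F)=\ch(F|_{\is})+\delta\cdot\pi_*\ch(F).$$
\end{prop}

\begin{proof}
Rationally, $K^0(E_Y)$ is a free $K^0(Y)$-module on $1$ and $\mathbf{u}$. Both sides are linear over $K^0(Y)$. They agree on $\mathbf{u}$ by definition. They agree on $1$ because the constants are the only harmonic forms in $\Omega^0\oplus\Omega^1\oplus\Omega^+$.
\end{proof}

\section{The half signature complex with rough connections}

The instanton equation requires other function spaces than $L^2$. In this section we show that they lead to the same index map.

\subsection{Strongly continuous Fredholm families}

Our Banach bundles have strongly continuous transition functions, and bundle maps are strongly continuous. Over a compact space $Y$, we call a bundle map \emph{compact} if it takes bounded sets to relatively compact subsets of the total space. We call it \emph{Fredholm} if it is invertible modulo compact maps. The next lemma belongs to the theory of collectively compact operators \cite{Anselone}.

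\begin{lemma}\label{openness}
If $T$ is Fredholm and $T_{y}$ is invertible, then $T$ has a strongly continuous inverse near $y$.
\end{lemma}

\begin{proof}
Let $S$ be a parametrix. Suppose that $y_i\to y$, $\|v_i\|=1$ and $T_{y_i}v_i\to0$. Since $ST-1$ is compact, a subsequence of $(v_i)$ converges to a unit vector in $\ker T_y$, which is impossible. So $T$ is uniformly bounded below near $y$. After adding a constant finite rank operator we can assume that $S_y$ is invertible, and then $S$ is also injective near $y$. The numerical indices of $T$ and $S$ add up to zero, so both operators are invertible near $y$. Uniformly bounded inverses of a strongly continuous family are strongly continuous.
\end{proof}

It follows in the usual way that a Fredholm map becomes surjective after adding finitely many sections of the target, and that the kernel is then a vector bundle. This defines an index in $K^0(Y)$, or in $KO^0(Y)$, which is homotopy invariant and additive under composition.

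\subsection{The complex}

Fix a metric on $E$. In a local trivialization, the $g_b$-anti-self-dual forms are the graph of a map $\mu_b:\Lambda^-_0\to\Lambda^+_0$ between the round bundles, with $|\mu_b|\leq k_0<1$. We identify the self-dual part $\omega^+$ of a $2$-form with $\omega_0^+-\mu_b\omega_0^-$.

For $1<s<\infty$, the map $\omega\mapsto\omega_0^+$ is an isomorphism from the exact $L^s$-forms on $S^4$ to $L^s(\Lambda_0^+)$. The operator $S:\omega_0^+\mapsto\omega_0^-$ is an isometry on $L^2$ by Stokes' theorem. By interpolation, we can fix $r\in(2,4)$ with $k_0\|S\|_{L^r}<1$. A Neumann series now gives the basic estimate of \cite{DS},
\begin{equation}\label{meyers}
\|da\|_{L^r}\leq C\|d^+a\|_{L^r}.
\end{equation}
It also gives strongly continuous operators $P_b:L^s(\Lambda^+)\to W^{1,s}(\Lambda^1)$ for $s=2,r$, with $d^+P=1$ and $d^*P=0$. Here $d^*$ and $\Delta$ refer to the round metric. With $Q=\Delta^{-1}d^*$, we have
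\begin{equation}\label{homotopy}
dQ+Pd^+=1,\qquad\mbox{and $1-Qd$ has rank one.}
\end{equation}

For a real or complex vector bundle $F$ on $E_Y$, consider the Banach bundles over $Y$ with fibres
$$C^0=W^{1,2r}(F),\qquad C^1=\{a\in L^{2r}(\Lambda^1\otimes F):da\in L^r\},\qquad C^2=L^r(\Lambda^+\otimes F).$$
The inclusions $W^{1,2r}\subseteq L^\infty$ and $W^{1,r}\subseteq L^{2r}$ are compact. We allow bundles $F$ whose transition functions are continuous families in $W^{1,2r}$. Such a bundle is isomorphic to $\operatorname{im}q$ for a projection $q$ over $\Lip_\pi(E_Y)$, by density. A \emph{connection} on $F$ is a family $d_A=qdq+a$, where $a$ is a continuous section of $C^1(\operatorname{End}F)$. Its curvature $F_A$ is a continuous family in $L^r$.

\begin{prop}\label{rough}
For any connection, $d_A:C^0\to C^1$ has a left inverse modulo compact maps. For any such left inverse $Q'$, the map
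$$(Q',d_A^+):C^1\to C^0\oplus C^2$$
is Fredholm, and its index depends only on $F$. For complex $F$ the index is $-I(F)$.
\end{prop}

For real $F$, we write $-I_\R(F)\in KO^0(Y)$ for this index.

\begin{proof}
Write $\equiv$ for equality modulo compact maps. Locally in $Y$, put $Q_F=qQ$ and $P_F=qP$. We have $d_A=d+\alpha$ on forms with values in $F$, and $d_Aq=qd+\beta$ on $\R^N$- or $\C^N$-valued forms, for continuous families $\alpha,\beta$ of matrices of $1$-forms in $L^{2r}$. By \eqref{homotopy} and the compact inclusions,
$$Q_Fd_A\equiv1,\qquad d_A^+P_F\equiv1,\qquad d_A^+d_A=F_A^+\equiv0.$$
Moreover, $K:=d_AQ_F+P_Fd_A^+-1$ is given by $Ka=\beta Qa+qP(\alpha\wedge a)^+$, which is compact as a map into $L^{2r}$. The map
$$d_A^+K=F_A^+Q_F+(d_A^+P_F-1)d_A^+$$
is compact too, so $K$ is compact on $C^1$ by \eqref{meyers}. These relations persist when $Q_F$ and $P_F$ are patched by a partition of unity on $Y$.

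Set $R=(d_A,P_F):C^0\oplus C^2\to C^1$ and $T=(Q_F,d_A^+)$. Then $RT\equiv1$, and $TR$ is unipotent modulo compact maps. So $R$ is Fredholm. Also $(Q',d_A^+)R$ is unipotent modulo compact maps, so $(Q',d_A^+)$ is Fredholm with index $-\ind R$. Since connections form a convex set, the index depends only on $F$.

It remains to compare with $I$. Take $d_A=qdq$, so that $\alpha$, $\beta$ and $F_A$ are bounded. The argument above then also applies to the larger spaces
$$W^{1,2},\qquad\{a\in L^2:da\in L^2\},\qquad L^2,$$
with the same $R$ and $T$. The smaller spaces are dense, so passing to the larger ones cannot decrease the numerical index of $R$ or of $T$. These two indices add up to zero in both settings, so they are unchanged. If we stabilize $T$ so that it is surjective on the smaller spaces, then it is surjective on the larger ones and has the same kernel bundle. Finally, on the larger spaces we may take $Q'=(1+d_F^*d_F)^{-1}d_F^*$, with adjoints formed in $g_b$. Then $(Q',d_F^+)$ and $(d_F^*,d_F^+)$ have the same stabilized kernels.
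\end{proof}

\part{Instantons as bordisms}\label{partinstanton}

\section{The family of moduli spaces}

In this section and the next, $B$ is a closed, connected, oriented smooth manifold. We fix a point $b_0\in B$ and choose the metric so that it is round over $b_0$ in some trivialization. We write $G=Sp(2)$.

\subsection{The configuration space}

Let $\mathcal{B}_b$ be the set of isomorphism classes of $G$-bundles on $E_b$ with $c_2=1$, equipped with a connection of class $C^1$ in the above sense and a frame at $\is(b)$. It is the quotient of an affine Banach space by the group of $W^{1,2r}$ gauge transformations that are trivial at $\is$. The action is smooth and free. It is proper, by the formula $dg=gA-A'g$. By Proposition \ref{rough}, $d_A$ has closed complemented range. So the slice theorem makes $\mathcal{B}_b$ a smooth metrizable Banach manifold, as in \cite{DS}. The group $G$ acts smoothly by changing the frame.

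These manifolds form a bundle $\mathcal{B}\to B$. There is a $G$-equivariant universal bundle $\F\to\mathcal{B}\times_BE$, of complex rank four, and $\F|_{\is}$ is the standard representation. The map $\Psi(A)=F_A^+$ is an equivariant section of the Banach bundle $C^2(\ad\F)\to\mathcal{B}$. We denote its zero set by $Z$.

Call a map $(b,x)\mapsto\Phi(b,x)$, with $x$ and $\Phi$ in Banach spaces, \emph{tame} if it is continuous, of class $C^2$ in $x$, and its first two $x$-derivatives are locally bounded. Its first derivative is then strongly continuous, and tame maps are closed under composition. The transition maps of $\mathcal{B}$ and of $C^2(\ad\F)$ are tame. Indeed, a Lipschitz family lifts locally to the bundle, continuously in $W^{1,2r}$, and then acts on connections by a strongly continuous family of affine maps. The section $\Psi$ is quadratic in slices, so it is tame.

Along $Z$, the fibrewise linearization $L$ of $\Psi$ is $d_A^+$, acting on the quotient of $C^1$ by the infinitesimal gauge transformations that vanish at $\is$. By Proposition \ref{rough} it is Fredholm, with index
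\begin{equation}\label{tangent}
\mathcal{T}=\ad\F|_{\is}-I_\R(\ad\F).
\end{equation}
The right hand side is defined over all compact subsets of $\mathcal{B}$.

\begin{lemma}\label{orientable}
The pullback of $\mathcal{T}$ along any loop in $\mathcal{B}$ is orientable.
\end{lemma}

\begin{proof}
Over a loop, $\F$ is a bundle on a closed $5$-manifold, so it is pulled back from $S^4\subseteq BG$. Comparing first Pontryagin classes gives $\ad\F-10=3(\F_\R-8)$ in $\widetilde{KO}{}^0(S^4)=\Z$. Now $I_\R(1)$ is trivial, and $I_\R(\F_\R)$ is orientable because it is complex. The bundle $\ad\F|_{\is}$ is trivial.
\end{proof}

\subsection{Compactness}

Let $\mathcal{P}\to B$ be the bundle of probability measures on the fibres of $E$, in the weak$^*$ topology. It is compact, and contains $E$ as the set of Dirac measures. The normalized energy density $m_A=|F_A|^2\mathrm{vol}/\|F_A\|_{L^2}^2$ defines a continuous $G$-invariant map $m:\mathcal{B}\to\mathcal{P}\setminus E$. On $Z$ it is the Chern-Weil form of $c_2$.

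\begin{prop}\label{proper}
The map $m:Z\to\mathcal{P}\setminus E$ is proper.
\end{prop}

\begin{proof}
We begin with a local estimate. Let $A$ be anti-self-dual on the unit ball, for a metric with $|\mu|\leq k_0$, and let $\|F_A\|_{L^2}$ be small. Uhlenbeck's theorem \cite{Uhlenbeck} gives a gauge in which $A\in W^{1,r}$, $d^*A=0$ and $\|A\|_{L^4}\leq C\|F_A\|_{L^2}$. The theorem extends to our connections by mollifying and passing to the limit. For a cutoff function $\chi$, the estimate \eqref{meyers} and the equation $d^+A=-(A\wedge A)^+$ give
$$\|\chi A\|_{W^{1,r}}\leq C\|A\|_{L^4}+C\|A\|_{L^4}\|\chi A\|_{L^{4r/(4-r)}}.$$
The last term can be absorbed by the Sobolev inequality. Hence $\|\chi A\|_{W^{1,r}}\leq C\|F_A\|_{L^2}$.

Suppose that a sequence of anti-self-dual connections has small energy on each ball of a fixed cover. By the estimate, a subsequence converges in local gauges, weakly in $W^{1,r}$ and strongly in $L^{2r}$. After passing to a further subsequence, the transition functions converge in $W^{1,2r}$. So the gauges can be patched together as in \cite{Uhlenbeck}.

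Now let $(b_i,A_i)\in Z$ with $b_i\to b$ and $m_{A_i}\to m_\infty$. Assume first that $m_\infty$ has no atoms. The previous paragraph then applies on all of $S^4$. After passing to a subsequence and changing gauge, $A_i\to A$ in $L^{2r}$ and $F_{A_i}\to F_A$ weakly in $L^r$. Since $\mu_{b_i}\to\mu_b$ in measure, $A$ is anti-self-dual for $g_b$. The equations now show that the $g_{b_i}$-self-dual part of $d(A_i-A)$ tends to zero in $L^r$. By \eqref{meyers}, $A_i\to A$ in $C^1$. The frames range over a compact set, so a subsequence converges in $Z$.

Assume next that $m_\infty$ has an atom of mass $\lambda>0$ at $x$. Choose $\rho_i\to0$ so slowly that the balls about $x$ of radii $\rho_i/2$ and $4\rho_i$ both have $m_{A_i}$-mass tending to $\lambda$. Rescale by $\rho_i^{-1}$, which preserves energy and the bound on $\mu$. The energy on the annulus $\{1/2<|y|<4\}$ tends to zero, and the annulus is simply connected. Along a subsequence we therefore have gauges on $\{1<|y|<2\}$ in which $A_i\to0$ in $L^{2r}$ and $dA_i\to0$ in $L^r$. Cut $A_i$ off there, and extend it outwards by the trivial connection. The result is a connection on $S^4$ whose Chern number is $\lambda+o(1)$. Hence $\lambda=1$ and $m_\infty\in E$.
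\end{proof}

Let $\vartheta\in H^5(\mathcal{P},E)$ be the coboundary of $u\in H^4(E)$. By continuity of \v{C}ech cohomology, we can lift it to $H^5(\mathcal{P},\mathcal{N})$ for a closed neighbourhood $\mathcal{N}$ of $E$. Then $m^*\vartheta$ is an equivariant class on $\mathcal{B}$, and its support meets $Z$ in a compact set by Proposition \ref{proper}.

\subsection{Finite-dimensional reduction}

A zero set of a continuous section of an oriented vector bundle carries a localized Euler class, the pullback of the Thom class. We now describe compact parts of $Z$ in this way.

\begin{prop}\label{reduction}
Let $Z_0\subseteq Z$ be compact and $G$-invariant. There are an orthogonal representation $W$ of $G$, an invariant open set $O\subseteq B\times W$, an oriented $G$-vector bundle $\mathcal{V}\to O$ with a continuous equivariant section $\psi$, and an equivariant map $\varrho:O\to\mathcal{B}$ over $B$, such that the following holds.
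\begin{enumerate}
\item The map $\varrho$ identifies $\psi^{-1}(0)$ with a neighbourhood of $Z_0$ in $Z$.
\item Over $Z_0$, the virtual $G$-bundle $W-\mathcal{V}$ is the index of $L$.
\item Let $H\subseteq G$ be a circle, and suppose that the $H$-invariant part of $L$ is surjective along $Z_b^H$. Then the localized Euler class of $\psi:O_b^H\to\mathcal{V}^H$ is Poincar\'e dual to the manifold $Z_b^H\cap O$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $r>2$, the function $\|a\|_{L^{2r}}^{2r}+\|da\|_{L^r}^r$ is of class $C^2$, with derivatives that are bounded on bounded sets. So $\mathcal{B}$ has tame bump functions. By compactness, finitely many tame sections of $C^2(\ad\F)$ span the cokernel of $L$ at every point of $Z_0$. Convolving them with $G$-finite functions that approximate the identity of $G$, we obtain a finite-dimensional representation $V$ and a tame equivariant bundle map $\sigma:V\to C^2(\ad\F)$ such that $L-\sigma$ is surjective along $Z_0$. Let $U$ be a small invariant neighbourhood of $Z_0\times\{0\}$ in
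$$\{(z,v)\in\mathcal{B}\times V:\Psi(z)=\sigma(z)v\}.$$

Near a point of $Z_0$, add finitely many linear coordinates to $\Psi-\sigma v$ so that its fibre derivative at that point becomes invertible. By Proposition \ref{rough} and Lemma \ref{openness}, the derivative stays uniformly invertible when $b$ varies. The second derivatives are bounded, so the inverse function theorem applies on a ball of uniform radius and gives a tame inverse. Thus $U\to B$ has finite-dimensional product charts with tame transition maps. The zero set of $v:U\to V$ is a neighbourhood of $Z_0$ in $Z$. Along this set the vertical tangent bundle is $T_vU=\ker(L-\sigma)$, so $T_vU-V$ is the index of $L$. By \eqref{tangent} and Lemma \ref{orientable}, $T_vU$ is orientable after shrinking $U$.

Finitely many tame functions separate the points and the vertical tangent vectors of $U$ near $Z_0$. Convolving as before, and shrinking $U$, we obtain an equivariant embedding $U\subseteq B\times W$ over $B$. The fibres $U_b$ are $C^2$ submanifolds of locally bounded curvature, and they vary continuously in the $C^1$ topology. Hence the fibrewise nearest point projection $\varrho_0:O\to U$ is defined on an invariant neighbourhood $O$ of $Z_0$. It identifies $O$ with a neighbourhood of the zero section in the normal bundle $\nu$ of $U$. Put
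$$\mathcal{V}=\varrho_0^*\nu\oplus V,\qquad\psi(x)=\big(x-\varrho_0(x),\,v(\varrho_0(x))\big),$$
and let $\varrho$ be $\varrho_0$ followed by the projection to $\mathcal{B}$. The bundle $\mathcal{V}$ is orientable because $T_vU$ is. Items (1) and (2) are now clear. Under the hypothesis of (3), the map $v:U_b^H\to V^H$ is a submersion along its zero set, which proves (3).
\end{proof}

\section{Localization and rigidity}

\subsection{The fixed point sets}

Let $T=T_1\times T_2\subseteq Sp(1)\times Sp(1)\subseteq G$ be the maximal torus, with $H^*(BT)=\Q[t_1,t_2]$.

\begin{lemma}\label{fixed}
The stabilizer in $T$ of a point of $\mathcal{B}$ has identity component $\{1\}$, $T_1$ or $T_2$. Over $\mathcal{B}^{T_2}$ the universal bundle splits, together with its connection, as
$$\F=\F_1\oplus\Lambda\oplus\bar\Lambda.$$
Here $\F_1$ is an $Sp(1)$-bundle of charge one, and $\Lambda$ is a line bundle with $c_1(\Lambda)=t_2$. Over $Z^{T_2}$, the connection on $\Lambda$ is trivial.
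\end{lemma}

\begin{proof}
An element $(\zeta_1,\zeta_2)$ in the Lie algebra of the stabilizer extends to a parallel endomorphism with eigenvalues $\pm i\zeta_1$ and $\pm i\zeta_2$. If both $\zeta_j$ are non-zero, the bundle splits as $F'\oplus\overline{F'}$. Then its Chern number is $2c_2(F')$, which is even. This proves the first claim. For $(\zeta_1,\zeta_2)=(0,1)$, the eigenbundles give the splitting. The class $c_1(\Lambda)$ is determined by its restriction to $\is$. An anti-self-dual connection on a line bundle over $S^4$ is flat by Stokes' theorem, and hence trivial.
\end{proof}

So $Z^{T_2}$ is the framed moduli space of $Sp(1)$-instantons of charge one. Consider its fibre $M$ over $b_0$, where the metric is round and solutions are smooth in a suitable gauge. By \cite{AHS}, the invariant part of $L$ is surjective along $M$, and $M$ is a principal $SO(3)$-bundle over an open $5$-ball. The map $m$ extends continuously to the closed ball, as the identity map of its boundary $S^4=E_{b_0}$; see also \cite{Donaldson}. Therefore $m^*\vartheta$ generates the compactly supported cohomology of the open ball. Since $M/T_1$ is the product of the ball with $Sp(1)/T_1=S^2$, we get
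\begin{equation}\label{nonzero}
\int_{M/T_1}t_1\cdot m^*\vartheta\neq0.
\end{equation}

Choose a compact invariant set $Z_0\subseteq Z$ that contains the part of the support of $m^*\vartheta$ in $Z$ and meets $M$ in a connected set. For instance, take the preimage under $m$ of a suitable compact set, together with the $G$-orbit of the part of $M$ over a large closed ball. We apply Proposition \ref{reduction} to $Z_0$, and set
$$\theta=\eul(\mathcal{V},\psi)\cdot\varrho^*m^*\vartheta\in H_G^*(O,O\setminus Z_0).$$
Write $O_j=O^{T_j}$. By Lemma \ref{fixed}, the sets $O_1$ and $O_2$ are disjoint, $T$ acts locally freely on their complement, and $T_1$ acts locally freely on $O_2$. Integrals over quotients by locally free actions are defined by the Chern-Weil construction. The moving parts of $W$ and of $\mathcal{V}|_{O_2}$ carry the complex structures for which the $T_2$-weights are positive. This orients $O_2$ and $\mathcal{V}^{T_2}$. Put
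$$\theta_2=\eul(\mathcal{V}^{T_2},\psi)\cdot\varrho^*m^*\vartheta\in H^*_{T_1}(O_2,O_2\setminus Z_0).$$

Let $\mathcal{R}=H^*(B)$, and let $w$ be a variable of degree four. We map $\mathcal{R}[w]$ to $H^*_{T_1}(O_2)$ by $w\mapsto t_1^2$, and define the functional
$$\phi:\mathcal{R}[w]\to\R,\qquad\phi(\alpha)=\int_{O_2/T_1}\theta_2\,t_1\,\alpha.$$
Let $\mathfrak{r}$ be the ideal of all $\alpha$ with $\phi(\alpha\mathcal{R}[w])=0$.

\begin{lemma}\label{injective}
It holds that $\mathfrak{r}\cap\mathcal{R}=0$.
\end{lemma}

\begin{proof}
The invariant part of $L$ has numerical index $\dim M=8$, so $\phi$ vanishes outside degree $\dim B$. If $\alpha\in\mathcal{R}$ is Poincar\'e dual to $b_0$, then $\phi(\alpha)$ is an integral over the fibre at $b_0$. By Proposition \ref{reduction}(3), and since $Z_0\cap M$ is connected, it equals the integral \eqref{nonzero} up to sign. So $\phi|_{\mathcal{R}}$ is a non-zero multiple of $\int_B$, and the lemma follows from Poincar\'e duality.
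\end{proof}

\subsection{The normal index bundle}

We introduce the power series
$$\gamma(z)=2\cosh\sqrt{z},\qquad\kappa(w,e)=\frac{\gamma(w)-\gamma(w-e)}{e}=1+\frac{2w-e}{12}+\cdots.$$
Over the compact set $Z_0^{T_2}$, consider the $T_1$-equivariant virtual bundle
$$J=\F_1|_{\is}-I(\F_1).$$

\begin{lemma}\label{normal}
The part of $\ind L$ that is moved by $T_2$ is $J$, with $T_2$ acting by weight one. Moreover,
$$\ch J=\delta\cdot\kappa(w,e).$$
In particular $J$ has rank two, and its odd Chern classes vanish.
\end{lemma}

\begin{proof}
Over $Z^{T_2}$ we have $\ad\F=\ad\F_1\oplus\R\oplus\Lambda^2\oplus(\F_1\otimes\Lambda)$, and $L$ splits accordingly. The first two summands are fixed by $T_2$. On $\Lambda^2$ the connection is trivial, so this part of $L$ is invertible. The last summand has weight one, and contributes $J$ by Proposition \ref{rough}.

The bundle $\F_1$ has charge one and $c_2(\F_1|_{\is})=-t_1^2=-w$. By the Leray-Hirsch theorem, $c_2(\F_1)=u-w$. Since $u^2=eu$, we get
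$$\ch\F_1=\gamma(w-u)=\gamma(w)-u\,\kappa(w,e).$$
Now apply Proposition \ref{indexformula} to the compact approximations $Y=Z_0^{T_2}\times_{T_1}S^{2j+1}$ of the Borel construction.
\end{proof}

Let $h_k\in\mathcal{R}[w]$ be the component of degree $4k$ in the inverse of the total Chern class of $J$, computed formally from $\ch J=\delta\kappa(w,e)$. The inverse Euler class of the moving part of $\ind L$ is then
\begin{equation}\label{inverseeuler}
\sum_{k\geq0}h_k\,t_2^{-2k-2}.
\end{equation}

\subsection{The relation from the bordism}

The next proposition is the main step in the proof of Theorem \ref{rigidity}.

\begin{prop}\label{relation}
For every $k\geq1$, it holds that $h_k-w^k\in\mathfrak{r}$.
\end{prop}

\begin{proof}
We first extend $w$ to a $G$-equivariant class on $O$. Put
$$\hat w=\varrho^*\big(\pi_*c_4(\F)-c_2(\F|_{\is})\big)\in H_G^4(O).$$
On $O_2$, Lemma \ref{fixed} gives $c_4(\F)=-t_2^2c_2(\F_1)$ and $c_2(\F|_{\is})=-t_1^2-t_2^2$. So $\hat w$ restricts to $t_1^2$. Every $\alpha\in\mathcal{R}[w]$ therefore extends to a class $\hat\alpha\in H_G^*(O)$. Consider the compactly supported class
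$$\eta=\theta\,\hat\alpha\cdot t_1t_2(t_1^{2k}-t_2^{2k})\in H^*_{T,c}(O).$$

Remove disjoint invariant tubular neighbourhoods of $O_1$ and $O_2$ from $O$. What remains is an oriented manifold with a locally free action of $T$. Its boundary consists of two sphere bundles $S_1$ and $S_2$, and Stokes' theorem gives
$$\int_{S_1/T}\eta+\int_{S_2/T}\eta=0.$$
Let $\varsigma\in G$ be the element that interchanges the two factors $Sp(1)$. We choose the tubular neighbourhoods so that $\varsigma S_1=S_2$. Since $G$ is connected, $\varsigma$ preserves the orientation of $O$ and fixes the $G$-equivariant class $\theta\hat\alpha$. It reverses the orientation of $T$, and it changes the sign of $t_1t_2(t_1^{2k}-t_2^{2k})$. The two signs cancel, so the two integrals are equal. Hence both vanish.

We compute the integral over $S_2/T$ by first integrating along the fibres of $S_2/T_2\to O_2$. These are weighted projective spaces. Up to a non-zero constant, the fibre integral is $\Res_{t_2}\big(\eta|_{O_2}/\eul(W^{\rm mov})\big)$, where $W^{\rm mov}$ is the normal bundle of $O_2$; see \cite{GK}. Here $\Res_{t_2}$ is the coefficient of $t_2^{-1}$ in the expansion in decreasing powers of $t_2$. On $O_2$, the section $\psi$ takes values in $\mathcal{V}^{T_2}$, so $\theta|_{O_2}=\theta_2\,\eul(\mathcal{V}^{\rm mov})$. The class $\theta_2$ is supported on $Z_0^{T_2}$. On this set, $\eul(\mathcal{V}^{\rm mov})/\eul(W^{\rm mov})$ is given by \eqref{inverseeuler}, by Proposition \ref{reduction}(2) and Lemma \ref{normal}. Finally,
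$$\Res_{t_2}\Big(t_1t_2(t_1^{2k}-t_2^{2k})\sum_{j\geq0}h_jt_2^{-2j-2}\Big)=t_1(w^k-h_k).$$
We conclude that $\phi\big(\alpha(w^k-h_k)\big)=0$ for every $\alpha$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Both sides are natural in $B$, and rational homology is generated by maps from closed oriented smooth manifolds. So we can assume that $B$ is a connected manifold of this kind.

We compute, degree by degree, in $\mathcal{R}[w]/\mathfrak{r}$. By Proposition \ref{relation}, the total Chern class of $J$ is $(\sum_kw^k)^{-1}=1-w$. As $J$ has rank two, its Chern character is $\gamma(w)$. Lemma \ref{normal} now gives
\begin{equation}\label{master}
\delta\cdot\kappa(w,e)=\gamma(w)\qquad\mbox{modulo }\mathfrak{r}.
\end{equation}
In degree four this reads $\delta_1+\frac{2w-e}{6}=w$. So $w$ is congruent to
$$w_0:=\tfrac32\delta_1-\tfrac14e\in\mathcal{R}.$$
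Substituting in \eqref{master}, we see that each homogeneous component of $\delta\kappa(w_0,e)-\gamma(w_0)$ lies in $\mathfrak{r}\cap\mathcal{R}$. This intersection is zero by Lemma \ref{injective}, so $\delta=\gamma(w_0)/\kappa(w_0,e)$.

With $x$ and $y$ as in the theorem, $w_0=(x+y)^2/4$ and $w_0-e=(x-y)^2/4$. Therefore
$$\delta=\frac{xy\cosh\frac{x+y}{2}}{2\sinh\frac x2\sinh\frac y2}=\frac{xy}{2}\left(\coth\frac x2\coth\frac y2+1\right).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{plthm}]
It suffices to consider an oriented PL microbundle of rank four over a finite complex. Realize it as the germ of a PL $S^4$-bundle along a section. By Proposition \ref{plindex}, $6\delta_1-3e=p_1$. So Theorem \ref{rigidity} computes $\delta$ with $xy=e$ and $x^2+y^2=p_1$. Reversing the orientation fixes $p_1$ and changes the sign of $e$, so the same theorem computes $\bar\delta$ with $y$ replaced by $-y$. Adding the two formulas and using Proposition \ref{plindex} again, we get
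$$4\hat L(p_1,p_2,p_3,\ldots)=\delta+\bar\delta=xy\coth\frac x2\coth\frac y2=4\hat L(p_1,e^2,0,\ldots).$$
The component of $\hat L$ in degree $4k$ is a non-zero multiple of $p_k$ plus a polynomial in $p_1,\ldots,p_{k-1}$. The theorem follows by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{discthm}]
Over $S^{4k}$ with $k\geq2$, we have $e=0$. So Theorem \ref{plthm} shows that $p_k$ vanishes on $\pi_{4k}BPL(4)$, which is item (1).

Put $j=4k-1$ and let $\ell>2k+1$ be prime. By \eqref{morlet}, the Gromoll map is the stabilization $\pi_j(PL(4)/O(4))\to\pi_j(PL/O)$. The group $\pi_{j-1}O(4)=\pi_{j-1}(S^3)^2$ is finite. It has no $\ell$-torsion, since $j-1<2\ell$. So every class in $\pi_j(PL(4)/O(4))$ has a multiple, prime to $\ell$, which lifts to $\pi_jPL(4)$.

The group $\pi_jPL\otimes\Q\cong\Q$ is detected by $p_k$. By item (1), the image of $\pi_jPL(4)$ in $\pi_jPL$ is therefore torsion. Let $\mathbf{G}$ be the monoid of stable self-equivalences of spheres, and consider the exact sequence
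$$\pi_{4k}(\mathbf{G}/PL)\cong\Z\to\pi_jPL\to\pi_j\mathbf{G}.$$
The first map is injective, because $\pi_{4k}\mathbf{G}$ is finite. So the torsion subgroup of $\pi_jPL$ embeds into the stable stem $\pi_j\mathbf{G}$. This group has no $\ell$-torsion, since $j<2\ell-3$. Hence every element in the image of the Gromoll map has order prime to $\ell$.
\end{proof}

\end{document}
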